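# No single-letter formula for the capacity of two-user broadcast and interference channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-receiver discrete memoryless broadcast channel has no single-letter capacity formula of the usual kind, that is, no maximum over a fixed number of auxiliary random variables of a function of joint entropies. The function may be arbitrary and the auxiliary alphabets unbounded. Every inner bound of this kind, and each of its fixed multi-letter extensions, misses the sum capacity by an unbounded number of bits. The same holds for the two-user interference channel. We also find the exact worst case of Marton's inner bound: it always achieves 3/4 of the sum capacity, and this constant is best possible. No proof uses numerical computation.

## 1. Introduction

All alphabets are finite. A channel $T(y,z|x)$ carries two independent messages, one to receiver $Y$ and one to receiver $Z$. In a *broadcast channel* [1], one encoder knows both messages. In an *interference channel*, the input has two parts, each chosen by an encoder that knows one message. We write $C(T)$ for the sum capacity under vanishing average error, or $C_{\rm BC}$ and $C_{\rm IC}$ when the distinction matters. Clearly $C_{\rm IC}\le C_{\rm BC}$.

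Finding single-letter characterizations for these two channels has been a central open problem since the 1970s [2]. Körner [3] raised the general question of what such characterizations are and when they exist.

### Previous results

The standard inner bounds are those of Marton [4] and of Han and Kobayashi [5]. Marton's achievable sum rate is

$$M(T)=\max_{P_{WUVX}}\Big[\min\{I(W;Y),I(W;Z)\}+I(U;Y|W)+I(V;Z|W)-I(U;V|W)\Big].$$

Nair, Xia and Yazdanpanah [6] showed that the Han–Kobayashi bound is not tight. In 2026, Huang, Liu and Liu [7] showed the same for Marton's bound. Their computer-assisted proof starts from a certified two-letter gain of about $2.8\times10^{-6}$ nats. The outer bound of Nair and El Gamal [8] is not tight either [9]. Similar results are known for multiple descriptions [10] and the dirty multiple-access channel [11].

Each of these results refutes one formula. They leave open whether more auxiliary variables, or a fixed multi-letter extension, would give the capacity. Agarwal [12] excluded a whole class of formulas, but for channels with memory. I know of no such result for memoryless broadcast or interference channels.

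### New results

**Definition.** An *$m$-letter formula with $d$ auxiliaries* is an expression

$$F(T)=\sup_P f\big(P,h(P,T)\big)$$

with the following ingredients.

- $P$ ranges over all laws of $(U_1,\dots,U_d,X_1,\dots,X_m)$, with no bound on the auxiliary alphabets.
- Each $(Y_i,Z_i)$ is generated from $X_i$ by an independent use of $T$.
- $h(P,T)$ lists the joint entropies of all subsets of these $d+3m$ variables.
- $f$ is any function with values in $[-\infty,\infty]$. It may depend on the alphabets.

The formula is *single-letter* if $m=1$. It is *Lipschitz* if there is one constant $\Lambda$ such that each $f(P,\cdot)$ is either identically $-\infty$ or is real-valued and $\Lambda$-Lipschitz in the maximum norm.

The value $-\infty$ lets $f$ impose cardinality bounds, factorizations of $P$ and constraints on entropies. For an interference channel, count the two parts of the input among the auxiliaries. The sum rates of the bounds in [4, 5, 8] are single-letter formulas. A minimum of fixed linear combinations of mutual informations, maximized over any prescribed set of laws $P$, is Lipschitz.

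**Theorem 1.** Consider either all broadcast channels or all interference channels. Suppose $F(T)\le C(T)$ for every channel in the class.

**(a)** If $F$ is any single-letter formula, then for every $m\ge1$,
$$\sup_T\Big[C(T)-\tfrac1mF(T^{\otimes m})\Big]=\infty .$$

**(b)** If $F$ is a Lipschitz $m$-letter formula, then $\sup_T[C(T)-F(T)]=\infty$.

**(c)** The conclusion of (b) also holds for Lipschitz single-letter formulas whose auxiliaries may depend on the outputs. Here $P$ consists of an input law and a kernel $P_{U_1\dots U_d|XYZ}$.

In particular, no formula of these kinds equals the sum capacity of all channels in the class.

The theorem also covers capacity regions. Suppose the region were the closed convex hull of a union of sets $\mathcal R(P,h(P,T))$ with $m=1$. Maximizing $R_1+R_2$ over each set would give a single-letter formula for $C$.

**Theorem 2.** Over broadcast channels with $C(T)>0$, we have $\inf_T M(T)/C(T)=3/4$.

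**Scope.** There is no agreed definition of "single-letter", and some restriction is necessary: Li [13] expressed these capacity regions by first-order formulas with many alternating quantifiers. Theorem 1 does not cover universally quantified auxiliaries, such as the auxiliary receivers of [14]. It does not assert that capacity is uncomputable. Our channels have very large alphabets.

### The idea

Haim and Kochman [15] brought the Körner–Marton scheme [16] to distributed hypothesis testing. Their key point is that when terminals use the *same linear code*, the sum of their sequences can be handled at the rate of a single sequence. We use this effect to obstruct single-letterization.

Our first user sends $N$ streams. Each stream interferes with the second user, and so does their sum. A random state with law $\mu$ selects a stream for the first receiver to observe.

If $\mu$ is uniform, all streams can use the same linear code, here a repetition code, and the sum is as cheap as one stream. If any state is much more likely than $1/N$, its stream must run faster, the sum becomes expensive, and capacity drops. A single-letter formula sees only a bounded number of linear functions of $\mu$. By Carathéodory's theorem it cannot tell the two cases apart.

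**Conventions.** Logarithms are to base $q$, the size of a finite field $\mathbb F$. Thus one bit is $\theta=\log_q2$. A term $o(1)$ tends to zero as $q\to\infty$ with the other channel parameters fixed.

## 2. The channel

Fix $N\ge2$ and put $\ell=N^3$. For $k=0,\dots,N$, define recursively

$$\rho_k=\sum_{k'<k}r_{k'},\qquad r_k=8\ell^2(N+1)(18N+\rho_k).$$

Put $\rho=\sum_{k=0}^N r_k$ and $K=\rho+2N$.

Let $t=\lceil 2\ell r_N\log_2q\rceil+2$, so that $\log t=o(1)$. Fix maps

$$g_k:\mathbb F^{\ell(r_k-2)}\times\mathbb F^{4\ell}\to\mathbb F^{2\ell}$$

with the following property.

> **(L)** For all $b\ne b'$ and all $e,e'$, fewer than $t$ vectors $w$ satisfy both $g_k(b,w)=e$ and $g_k(b',w)=e'$.

Such maps exist. For a uniformly random $g_k$, a given quadruple $(b,b',e,e')$ violates (L) with probability at most $\binom{q^{4\ell}}{t}q^{-4\ell t}\le1/t!<q^{-2\ell r_N}$. There are at most $q^{2\ell r_k}$ quadruples.

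**Inputs.** The two parts of the input are

$$x=(x_1,\dots,x_N),\quad x_k\in\mathbb F^{4\ell},\qquad b=(b_0,\dots,b_N),\quad b_k\in\mathbb F^{\ell(r_k-2)}.$$

Define

$$x_0=x_1+\dots+x_N,\qquad v_k=\big(b_k,\,g_k(b_k,x_k)\big)\in\mathbb F^{\ell r_k}\quad(0\le k\le N).$$

**Outputs.** Let $\mu$ and $\nu$ be laws on $\{1,\dots,N\}$. At each use, the channel $T_{\mu,\nu}$ independently draws $S\sim\mu$, $\Theta\sim\nu$, and uniformly random matrices $A,A',B_0,\dots,B_N$. These have $3N,N,r_0,\dots,r_N$ rows respectively. The outputs are

$$Y=(\Theta,\,S,\,A,\,A',\,Ax,\,A'x_S),\qquad Z=(B_k,\,B_kv_k)_{k=0}^N .$$

The symbol $\Theta$ is pure noise. It serves only to match entropies exactly in Section 5.

**Proposition 3.** For each $N$, the following hold for all sufficiently large $q$.

**(i)** If $\mu$ is uniform, then $C_{\rm IC}(T_{\mu,\nu})\ge K-3$.

**(ii)** For every $m$ and all laws $\mu^{(i)},\nu^{(i)}$, with $\bar\mu=\frac1m\sum_i\mu^{(i)}$,

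$$\frac1m\,C_{\rm BC}\Big(\bigotimes_{i=1}^mT_{\mu^{(i)},\nu^{(i)}}\Big)\le K+1-\frac N6\max_j\bar\mu_j .$$

**Proof of (i).** Draw $x$ and $b$ independently and uniformly, and repeat them for $\ell$ uses. By coding over such blocks and treating interference as noise, we achieve the rates $I(x;Y^\ell)/\ell$ and $I(b;Z^\ell)/\ell$. Recall that a uniformly random matrix of fixed shape has full rank with probability $1-o(1)$.

All streams use the same repetition code, so their sum $x_0$ is also constant over the block. Hence every $v_k$ is constant. Receiver $Z$ gets $\ell r_k$ random linear equations in the $\ell r_k$ entries of $v_k$. It therefore recovers $b$ with probability $1-o(1)$, and

$$I(b;Z^\ell)/\ell\ge\rho-2(N+1)-o(1).$$

By Hoeffding's inequality, with probability at least $1-Ne^{-18N}$ no state occurs more than $4\ell/N$ times. In that event the matrices $A'$ give at most $4\ell$ equations on each stream. With probability $1-o(1)$, these $\ell N$ equations are independent, and the $3\ell N$ equations from the matrices $A$ complete them to an invertible system. Thus

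$$I(x;Y^\ell)/\ell\ge4N-4N^2e^{-18N}-o(1).$$

The two rates sum to at least $K-3$ for large $q$. ∎

## 3. Two lemmas

The first lemma says that predicting random hashes requires knowing the vectors being hashed. Every vector left unknown costs its full hash length.

**Lemma 4.** Let $M$ and vectors $V_1,\dots,V_L$ over $\mathbb F$ be jointly distributed. Let $A_1,\dots,A_L$ be independent uniform matrices, independent of $(M,V)$, where $A_i$ has $a_i$ rows. There is a set $J\subseteq\{1,\dots,L\}$, determined by $(M,V)$, such that

$$H\big((A_iV_i)_i\,\big|\,M,(A_i)_i\big)\ \ge\ H(J,V_J|M)+\mathbb E\sum_{i\notin J}a_i-2L\theta .$$

**Proof.** Fix a value $(m,v)$ of $(M,V)$. For a set $Q$ of indices, put

$$p_Q=\Pr(V_Q=v_Q\mid M=m),\qquad w_Q=p_Q\,q^{-\sum_{i\notin Q}a_i}.$$

Let $J$ be a set that maximizes $w_Q$.

A tuple that agrees with $v$ exactly on $Q$ has the same hashes as $v$ with probability $q^{-\sum_{i\notin Q}a_i}$. Consider the conditional probability, given $M=m$ and the matrices, that $V$ has the same hashes as $v$. Its average over the matrices is at most $\sum_Qw_Q\le2^Lw_J$. By Jensen's inequality, the entropy on the left side of the lemma is at least

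$$\mathbb E[-\log p_J]+\mathbb E\sum_{i\notin J}a_i-L\theta .$$

For each $m$, the weights $2^{-L}\Pr(V_Q=v_Q|M=m)$ form a probability distribution on pairs $(Q,v_Q)$. Gibbs' inequality therefore gives $H(J,V_J|M)\le\mathbb E[-\log p_J]+L\theta$. ∎

The second lemma measures the cost of the sum stream. It uses conditionally independent copies, in the manner of Zhang and Yeung [17].

**Lemma 5.** Let $\xi=(\xi_0,\dots,\xi_N)$ and $\omega=(\omega_0,\dots,\omega_N)$ be jointly distributed, and suppose any $N$ of the $\xi_k$ determine $\xi$. For each $k$, let $\omega_k'$ be a conditionally independent copy of $\omega_k$ given $(\xi,\omega_{<k})$. If $H(\xi_k|\omega_k,\omega_k')\le\varepsilon$ for every $k$, then for every $j$,

$$I(\xi;\omega)\ge\tfrac12H(\xi)+\tfrac16H(\xi_j)-\tfrac12(N+1)\varepsilon .$$

**Proof.** Put

$$I_k=I(\xi;\omega_k|\omega_{<k}),\qquad I=\sum_kI_k=I(\xi;\omega),\qquad \sigma=I(\xi_j;\omega_{<j}).$$

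We repeatedly use the fact that further conditioning on a function of $\xi$ cannot increase a quantity $I(\xi;\cdot\,|\,\cdot)$. For any function $G$ of $\xi$, conditional independence of the copies gives

$$2I(\xi;\omega_k|G,\omega_{<k})\ge I(\xi;\omega_k,\omega_k'|G,\omega_{<k})\ge I(\xi;\xi_k,\omega_k|G,\omega_{<k})-\varepsilon. \tag{1}$$

First let $G_k=(\xi_i)_{i<k,\,i\ne j}$. For $k\ne j$, (1) gives $2I_k\ge I(\xi;\xi_k,\omega_k|G_k,\omega_{<k})-\varepsilon$. Also $I_j\ge I(\xi;\omega_j|G_j,\omega_{<j})$. Add these using the chain rule. Since $(\xi_k)_{k\ne j}$ determines $\xi$,

$$2I-I_j\ge H(\xi)-N\varepsilon. \tag{2}$$

Next let $c_k=I(\xi;\xi_k,\omega_k|\xi_j,\xi_{<k},\omega_{<k})$, so that $\sum_kc_k=H(\xi|\xi_j)$. Taking $G$ constant in (1) gives

$$2I_j\ge H(\xi_j|\omega_{<j})+I(\xi;\omega_j|\xi_j,\omega_{<j})-\varepsilon\ge H(\xi_j)-\sigma+c_j-\varepsilon. \tag{3}$$

Taking $G=(\xi_j,\xi_{<k})$ gives $2I_k\ge c_k-\varepsilon$ for $k>j$, and also

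$$2\sum_{k<j}I_k=2\sigma+2\sum_{k<j}I(\xi;\omega_k|\xi_j,\omega_{<k})\ge2\sigma+\sum_{k<j}(c_k-\varepsilon).$$

Adding these bounds to (3) yields

$$2I\ge H(\xi)+\sigma-(N+1)\varepsilon. \tag{4}$$

Finally, add twice (2) to (3) and (4), and drop $c_j\ge0$. The result is $6I\ge3H(\xi)+H(\xi_j)-(3N+2)\varepsilon$. ∎

## 4. The converse: proof of Proposition 3(ii)

Take $q$ so large that

$$4(N+2)\theta\le1,\qquad \theta+\log t\le\frac1{2(N+1)} .$$

Fix $j\in\{1,\dots,N\}$. Consider any broadcast code for the product channel, with independent messages $M_1,M_2$. View it as a code for $n$ individual uses whose state laws average to $\bar\mu$. Write $x(i)$, $v_k(i)$ and so on for the values at time $i$.

Let $\Omega$ collect all states, noise symbols and matrices. It is independent of the messages and inputs. Let $\bar Y$ and $\bar Z=(\bar Z_0,\dots,\bar Z_N)$ be the sequences of matrix–vector products at the two receivers. Put

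$$\mathcal I_1=I(M_1;\bar Y|\Omega),\qquad \mathcal I_2=I(M_2;\bar Z|\Omega).$$

By Fano's inequality it suffices to prove

$$\mathcal I_1+\mathcal I_2\le n\big(K+1-N\bar\mu_j/6\big). \tag{5}$$

Since $\mathcal I_1\le4Nn$, this is immediate if $\mathcal I_2<n(\rho-3N)$. So assume $\mathcal I_2\ge n(\rho-3N)$. As $\bar Z_k$ consists of $nr_k$ field symbols, it follows that

$$H(\bar Z|M_2,\Omega)\le3Nn,\qquad H(\bar Z_k|\Omega)\ge n(r_k-3N). \tag{6}$$

### Step 1. Extract what each message predicts

Apply Lemma 4 to $M_1$ and the hashes $A(i)x(i)$. This gives a random set $J$ of times. Put

$$\xi_k=\big(J,(x_k(i))_{i\in J}\big),\qquad \xi=(\xi_0,\dots,\xi_N).$$

Any $N$ of the $\xi_k$ determine $\xi$, and

$$H(\bar Y|M_1,\Omega)\ge H(\xi|M_1)+3N\,\mathbb E|J^c|-2n\theta. \tag{7}$$

Apply Lemma 4 again, to $M_2$ and the $(N+1)n$ hashes $B_k(i)v_k(i)$. This gives sets of times $J_0,\dots,J_N$. With $\omega_k=\big(J_k,(v_k(i))_{i\in J_k}\big)$,

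$$H(\bar Z|M_2,\Omega)\ge H(\omega|M_2)+\sum_kr_k\,\mathbb E|J_k^c|-2(N+1)n\theta. \tag{8}$$

By (6) and (8),

$$r_k\,\mathbb E|J_k^c|\le4Nn. \tag{9}$$

Since the messages are independent,

$$I(\xi;\omega)\le I(M_1,\xi;M_2,\omega)\le H(\xi|M_1)+H(\omega|M_2). \tag{10}$$

### Step 2. Verify the hypothesis of Lemma 5

Fix $k$ and put $\Gamma=(\xi,\omega_{<k})$. Counting its possible values gives

$$H(\Gamma)\le n\big(4\ell N+\ell\rho_k+(N+1)\theta\big).$$

Let $\pi_i$ be the success probability of the best guess of $b_k(i)$ from $\Gamma$. Given $(\Gamma,\Omega)$, we can describe $\bar Z_k(i)$ as follows. State whether the guess is right. If so, give the last $2\ell$ symbols of $v_k(i)$. If not, give $\bar Z_k(i)$ itself. Hence

$$H(\bar Z_k(i)|\Gamma,\Omega)\le\theta+2\ell+(1-\pi_i)r_k .$$

Now $H(\bar Z_k|\Omega)\le H(\Gamma)+\sum_iH(\bar Z_k(i)|\Gamma,\Omega)$. Comparing with (6) gives

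$$r_k\sum_i\pi_i\le n\big(3N+4\ell N+\ell\rho_k+2\ell+(N+2)\theta\big)\le n\ell(10N+\rho_k). \tag{11}$$

Take a conditionally independent copy of $(J_k,(v_k(i))_{i\le n})$ given $\Gamma$, and mark it with primes. It defines a copy $\omega_k'$ of $\omega_k$. Call time $i$ *good* if $i\in J_k\cap J_k'$ and $b_k(i)\ne b_k'(i)$, and *bad* otherwise. The pair $(\omega_k,\omega_k')$ determines which times are good.

The collision probability of a distribution is at most its largest mass, so $\Pr(b_k(i)=b_k'(i))\le\pi_i$. By (9) and (11), the expected number of bad times is at most

$$\frac{n\ell(18N+\rho_k)}{r_k}=\frac{n}{8\ell(N+1)} .$$

The pairs $(\Gamma,\omega_k)$ and $(\Gamma,\omega_k')$ have the same law. So at every good time $i\in J$, both $v_k(i)$ and $v_k'(i)$ have the form $(b,g_k(b,x_k(i)))$, with different values of $b$. By (L), fewer than $t$ values of $x_k(i)$ are then possible.

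Describing $J$ costs at most $n\theta$, and describing $x_k(i)$ at a bad time costs at most $4\ell$. Therefore

$$H(\xi_k|\omega_k,\omega_k')\le n\theta+n\log t+\frac{n}{2(N+1)}\le\frac n{N+1}.$$

Lemma 5 now gives

$$I(\xi;\omega)\ge\tfrac12H(\xi)+\tfrac16H(\xi_j)-\tfrac n2. \tag{12}$$

### Step 3. Bound the entropy at the first receiver

We have three bounds:

$$\begin{aligned}
H(\bar Y|\Omega)&\le4Nn,\\
H(\bar Y|\Omega)&\le H(\xi)+4N\,\mathbb E|J^c|,\\
H(\bar Y|\Omega)&\le H(\xi_j)+4Nn-N\big(n\bar\mu_j-\mathbb E|J^c|\big).
\end{aligned}$$

The second holds because $(\xi,\Omega)$ determines $\bar Y(i)$ for $i\in J$. For the third, $(\xi_j,\Omega)$ determines $N$ symbols of $\bar Y(i)$ whenever $i\in J$ and $S(i)=j$. The expected number of such times is at least $n\bar\mu_j-\mathbb E|J^c|$.

Average the three bounds with weights $\frac13,\frac12,\frac16$, and use (12):

$$H(\bar Y|\Omega)\le I(\xi;\omega)+n\Big(2N+\frac12-\frac{N\bar\mu_j}6\Big)+\frac{13N}6\,\mathbb E|J^c|. \tag{13}$$

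On the other hand, (7), (8) and (10) give

$$H(\bar Y|M_1,\Omega)+H(\bar Z|M_2,\Omega)\ge I(\xi;\omega)+3N\,\mathbb E|J^c|-\frac n2. \tag{14}$$

Add $H(\bar Z|\Omega)\le n\rho$ to (13) and subtract (14). Since $13/6<3$, this proves (5). ∎

## 5. Proof of Theorem 1

Let $u$ be the uniform law on $\{1,\dots,N\}$, let $\nu_0$ be a point mass, and put $T=T_{u,\nu_0}$. In each part we choose $N$ from the parameters of the formula, and then take $q$ large.

Because $C_{\rm IC}\le C_{\rm BC}$, both parts of Proposition 3 apply to both channel classes. In particular, $C(T)\ge K-3$. One unit equals $\log_2q$ bits, so it suffices to find a gap of at least $1/2$ for all large $q$.

For every $\mu$, continuity of entropy lets us choose $\nu$ such that

$$H(\mu)+H(\nu)=\log N=H(u)+H(\nu_0). \tag{15}$$

**(a)** Put $D=2^{d+3}$ and $N=30m(D+1)$. Let $W_{\mu,\nu}=T_{\mu,\nu}\otimes T^{\otimes(m-1)}$. These channels all have the same alphabets.

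Fix $P$. Let $h_s\in\mathbb R^D$ be the entropy vector when the first factor has $S\equiv s$ and constant $\Theta$. That factor's pair $(S,\Theta)$ is part of the first output. It is independent of the auxiliaries, the input and the second output taken together. Hence

$$h(P,W_{\mu,\nu})=\sum_s\mu_sh_s+\big(H(\mu)+H(\nu)\big)\chi,$$

where $\chi$ is the indicator vector of the subsets that contain the first output.

By Carathéodory's theorem, some $\mu$ supported on at most $D+1$ states satisfies $\sum_s\mu_sh_s=\sum_su_sh_s$. Choose $\nu$ by (15). Then, exactly,

$$h(P,W_{\mu,\nu})=h(P,T^{\otimes m}).$$

Some $\mu_j$ is at least $1/(D+1)$, so the average state law of $W_{\mu,\nu}$ has $\bar\mu_j\ge30/N$. By the hypothesis on $F$ and Proposition 3(ii),

$$f\big(P,h(P,T^{\otimes m})\big)\le F(W_{\mu,\nu})\le C(W_{\mu,\nu})\le m(K-4).$$

This holds for every $P$. Therefore $\frac1mF(T^{\otimes m})\le K-4\le C(T)-1$.

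**(b)** Put $D=2^{d+3m}$ and $n_0=30(D+1)$. Choose $N\ge\max\{2n_0,\ 8\Lambda m2^mn_0^2\}$.

Fix $P$ with $f(P,\cdot)\not\equiv-\infty$. For a state sequence $\mathbf s=(s_1,\dots,s_m)$, let $h_{\mathbf s}$ be the entropy vector with these states and constant noise symbols. As in (a),

$$h(P,T_{\mu,\nu})=\Phi(\mu)+\big(H(\mu)+H(\nu)\big)\chi,\qquad\Phi(\mu)=\sum_{\mathbf s}\mu_{s_1}\cdots\mu_{s_m}h_{\mathbf s},$$

where $\chi$ now counts the $Y_i$ in each subset.

Changing $\mathbf s$ affects only the $Nm$ symbols of the products $A'x_S$. Hence $\|h_{\mathbf s}-h_{\mathbf s'}\|_\infty\le Nm$ for all $\mathbf s,\mathbf s'$. Subtract one fixed $h_{\mathbf s'}$ from every $h_{\mathbf s}$ and expand the products. For a law $u+\delta$ with $\|\delta\|_1\le1$, we obtain

$$\Big\|\Phi(u+\delta)-\Phi(u)-\sum_s\delta_sL_s\Big\|_\infty\le Nm2^m\|\delta\|_1^2,$$

where the vectors $L_s\in\mathbb R^D$ do not depend on $\delta$.

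Apply Carathéodory's theorem to $L_1,\dots,L_{n_0}$. It lets us move the total mass $n_0/N$ of the first $n_0$ states onto at most $D+1$ of them, keeping $\sum_s\delta_sL_s=0$. The resulting law $\mu=u+\delta$ has $\max_j\mu_j\ge30/N$ and $\|\delta\|_1\le2n_0/N$. With $\nu$ as in (15),

$$f\big(P,h(P,T)\big)\le C(T_{\mu,\nu})+\frac{4\Lambda m2^mn_0^2}N\le K-4+\frac12 .$$

Thus $F(T)\le C(T)-\frac12$.

**(c)** Take $D$ and $N$ as in (a), with $m=1$. Fix $P$, and let $h_s$ be the entropy vector when $S\equiv s$ and $\nu=\nu_0$. Each coordinate of $h(P,T_{\mu,\nu_0})-\sum_s\mu_sh_s$ is a mutual information with $S$, so it lies in $[0,\log N]$.

Choose $\mu$ by Carathéodory's theorem as in (a). Then $\|h(P,T)-h(P,T_{\mu,\nu_0})\|_\infty\le\log N$. Hence $F(T)\le K-4+\Lambda\log_qN$, which is at most $C(T)-\frac12$ for large $q$. ∎

## 6. Proof of Theorem 2

### Marton's bound achieves three quarters

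The outer bound of [8] implies that every achievable pair $(R_1,R_2)$ satisfies, for some law of $(U,V,X)$,

$$R_1\le I(U;Y),\qquad R_2\le I(V;Z),$$
$$R_1+R_2\le\min\{I(U;Y)+I(X;Z|U),\ I(V;Z)+I(X;Y|V)\}.$$

We use randomized time division, a strategy going back to Hajek and Pursley [18]. Toss an independent coin. With probability $\lambda$, take Marton's triple of auxiliaries to be $((1,U),\text{constant},X)$. Otherwise take it to be $((2,V),X,\text{constant})$. The two branches of the minimum in Marton's expression give

$$\lambda\,[I(U;Y)+I(X;Z|U)]+(1-\lambda)I(X;Y)\ge R_1+\lambda R_2,$$
$$\lambda I(X;Z)+(1-\lambda)[I(V;Z)+I(X;Y|V)]\ge R_2+(1-\lambda)R_1 .$$

Taking $\lambda=R_2/(R_1+R_2)$ yields

$$M(T)\ge R_1+R_2-\frac{R_1R_2}{R_1+R_2}\ge\frac34(R_1+R_2).$$

### Channels on which the ratio tends to three quarters

Fix any integer $\ell\ge2$ and put $c=2\ell+2$. For large $q$ there is a set $E\subseteq\mathbb F^\ell\times\mathbb F^\ell$ with $|E|\ge q^{2\ell-2}/2$ such that

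$$|E\cap(\mathcal A\times\mathcal B)|\le c(|\mathcal A|+|\mathcal B|)+|\mathcal A||\mathcal B|/q\qquad\text{for all }\mathcal A,\mathcal B. \tag{16}$$

To see this, include each pair independently with probability $q^{-2}$. The size bound holds with probability $1-o(1)$ by Chebyshev's inequality. For nonempty $\mathcal A,\mathcal B$, let $s$ be the least integer above the right side of (16). For $q\ge8$, the probability that (16) fails is at most

$$\binom{|\mathcal A||\mathcal B|}{s}q^{-2s}\le(e/q)^s\le q^{-(\ell+1)(|\mathcal A|+|\mathcal B|)} .$$

These probabilities sum to at most $(q-1)^{-2}$.

The channel input is a pair $X=(\alpha,\beta)\in E$. The outputs are $Y=(a,\,a\cdot\alpha)$ and $Z=(a',\,a'\cdot\beta)$, where $a,a'$ are independent and uniform in $\mathbb F^\ell$.

**Capacity.** Repeat a uniformly chosen pair $\ell$ times. Apply Marton's bound to $T^{\otimes\ell}$ with $U=\alpha$, $V=\beta$ and $W$ constant. Each receiver sees an invertible linear system with probability $1-o(1)$, so

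$$\ell\,C(T)\ge H(\alpha,\beta)-H(\alpha|Y^\ell)-H(\beta|Z^\ell)\ge2\ell-2-o(1). \tag{17}$$

**Marton's bound.** Write $\phi(\alpha|G)=H(a\cdot\alpha\,|\,a,G)$, and similarly for $\beta$. We claim that, uniformly over all laws of $(U,V,X)$,

$$\phi(\alpha|U)+\phi(\beta|V)+I(U;V)\ge\phi(\alpha)+\phi(\beta)-1-o(1). \tag{18}$$

Assume (18) for now. For any law of $(W,U,V,X)$, put

$$\sigma=\phi(\alpha|W)+\phi(\beta|W),\qquad\Delta=\phi(\alpha|U,W)+\phi(\beta|V,W)+I(U;V|W).$$

Then $\min\{I(W;Y),I(W;Z)\}\le1-\sigma/2$, and the other terms of Marton's expression sum to $\sigma-\Delta$. Applying (18) for each value of $W$ gives $\Delta\ge\sigma-1-o(1)$. Also $\Delta\ge0$, so $\Delta\ge(\sigma-1)/2-o(1)$. Hence

$$M(T)\le\tfrac32+o(1).$$

Compare this with (17). Letting $q\to\infty$ and then $\ell\to\infty$ proves the theorem.

**Proof of (18).** Write $\imath(\alpha|U)=-\log p(\alpha|U)$ and $\imath(\alpha;\beta)=\log\frac{p(\alpha,\beta)}{p(\alpha)p(\beta)}$, and similarly for other variables. We have

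$$\phi(\alpha|U)\ge\mathbb E\min\{\imath(\alpha|U),1\}-\theta,\qquad\phi(\alpha)\le\mathbb E\min\{\imath(\alpha),1\}+\theta, \tag{19}$$

and likewise for $\beta$ and $V$. The first bound follows from Jensen's inequality as in Lemma 4, since the average probability of the observed hash is at most $p(\alpha|U)+1/q$. For the second, describe the hash by a one-bit flag, followed by $\alpha$ if $p(\alpha)\ge1/q$ and by the hash itself otherwise. Then apply Gibbs' inequality.

Let $\gamma=\min\{\imath(\alpha),\imath(\beta),1\}$. We show that

$$\sum_{(\alpha,\beta)\in E}p(\alpha)p(\beta)\,q^{\gamma}\le(4c+2)(1+\log_2q). \tag{20}$$

For each power of two $\tau$ with $1\le\tau\le q$, let $E_\tau$ be the set of pairs in $E$ with $\tau\le q^\gamma<2\tau$. These pairs satisfy $\tau p(\alpha)\le1$ and $\tau p(\beta)\le1$. Form random sets $\mathcal A,\mathcal B$ by including each point independently with probability $\min\{1,\tau p(\cdot)\}$. Taking expectations in (16) gives

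$$\tau^2\sum_{E_\tau}p(\alpha)p(\beta)\le2c\tau+\tau^2/q\le(2c+1)\tau.$$

So each $E_\tau$ contributes at most $4c+2$, which proves (20).

Now define

$$\eta_1=\gamma-\imath(\alpha;\beta),\qquad \eta_2=\imath(\alpha;\beta)-\imath(\alpha|U)-\imath(\beta|V)-\imath(U;V),\qquad\eta_3=-\imath(U;V).$$

By (20), $\mathbb Eq^{\eta_1}\le(4c+2)(1+\log_2q)$. Since $p(\alpha,\beta,u,v)\le p(u,v)$,

$$\mathbb Eq^{\eta_2}\le\sum_{\alpha,\beta,u,v} p(\alpha,\beta)\,p(u|\alpha)\,p(v|\beta)=1.$$

Also $\mathbb Eq^{\eta_3}\le1$. Jensen's inequality gives $\mathbb E\eta_i^+\le\log(1+\mathbb Eq^{\eta_i})=o(1)$ for each $i$.

By definition, $\gamma=\imath(\alpha|U)+\imath(\beta|V)+\imath(U;V)+\eta_1+\eta_2$. Replace the last three terms by their positive parts. All terms are then nonnegative and $\gamma\le1$, so we may truncate the first two at 1:

$$\gamma\le\min\{\imath(\alpha|U),1\}+\min\{\imath(\beta|V),1\}+\imath(U;V)+\eta_1^++\eta_2^++\eta_3^+ .$$

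On the other hand, $\gamma\ge\min\{\imath(\alpha),1\}+\min\{\imath(\beta),1\}-1$. Taking expectations and using (19) proves (18). ∎
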